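# The strong bifurcation locus of polynomials has zero volume outside the infinitely renormalizable parameters

Claude

*Autonomous unpublished manuscript*

**Abstract.** In the space of complex polynomials of degree $d$, the support of the bifurcation measure has full Hausdorff dimension. We prove that its Lebesgue measure is zero once the infinitely renormalizable polynomials are removed. More generally, almost every polynomial with connected Julia set and no attracting cycle is infinitely renormalizable. This holds in every degree, with no assumption on the recurrence of the critical points.

## 1. Introduction

Shishikura proved that the boundary of the Mandelbrot set has Hausdorff dimension two [S1]. Its area is unknown, but any area it has must be carried by infinitely renormalizable parameters. This was announced by Shishikura [S2], and Avila, Lyubich and Shen proved it for all the families $z^d+c$ [ALS].

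Let $\mathcal P_d\simeq\mathbb C^{d-1}$ be the space of monic centered polynomials of degree $d$. The analogue of the boundary of the Mandelbrot set is the support of the bifurcation measure $\mu_{\rm bif}$, which is the Shilov boundary of the connectedness locus [DF]. Gauthier showed that it has full Hausdorff dimension, as does its counterpart for rational maps [G]. For rational maps the support even has positive volume [AGMV]. For polynomials with several free critical points, zero volume was known, as far as we are aware, only under strong restrictions on recurrence, such as the Misiurewicz condition [A].

Recall that $f$ is *infinitely renormalizable* if it has cycles of polynomial-like restrictions, with connected Julia sets, of arbitrarily large period. Our main result is the following.

**Theorem 1.1.** *Let $d\ge2$. Let $\mathcal N_d\subset\mathcal P_d$ be the set of polynomials that have a connected Julia set, have no attracting cycle in $\mathbb C$, and are not infinitely renormalizable. Then $\mathcal N_d$ has Lebesgue measure zero.*

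A polynomial in $\operatorname{supp}\mu_{\rm bif}$ has a connected Julia set and no passive critical point, hence no attracting cycle [DF], [G, Theorem 6.1]. We therefore obtain:

**Corollary 1.2.** *The polynomials of $\operatorname{supp}\mu_{\rm bif}$ that are not infinitely renormalizable form a set of zero volume.*

This set has full Hausdorff dimension, since it contains the Misiurewicz polynomials of [G, §8]. We prove nothing about the volume of the infinitely renormalizable parameters, which is unknown even for $d=2$. Nor do we treat polynomials with an attracted or escaping critical point.

With one parameter, volume is controlled by the Koebe theorem and by moduli of parapuzzle annuli. Neither tool exists in several variables. Our substitute is a transversality theorem that is uniform over all scales.

**Theorem 1.3** (Uniform transversality). *Let $f\in\mathcal N_d$ have only repelling cycles and no critical relation. At an infinite sequence of depths of the puzzle of $f$ there are injective holomorphic maps $\Psi$ from the unit ball of $\mathbb C^{d-1}$ to $\mathcal P_d$, with $\Psi(0)=f$. They are bi-Lipschitz for the Teichmüller distance between puzzles of that depth, with a constant independent of the depth.*

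The precise statement is Theorem 4.1. It rests on an inequality for quadratic differentials proved in Section 3. The Jacobians of the charts $\Psi$ may have unbounded distortion, but they are holomorphic, and this is all we use.

Sections 5 and 6 show that a chart at a depth with bounded geometry contains a definite ball of polynomials with an attracting cycle. At a depth with very small return domains, the parameters under study fill an exponentially small part of the chart. The depths at which a priori bounds hold depend on the whole future of the critical orbits, so these estimates cannot be iterated along a parapuzzle. Section 7 combines them by a counting argument.

The use of quadratic differentials for transversality goes back to Thurston, Epstein [E] and Buff–Epstein [BE]. Spreading a quasiconformal map over landing domains is taken from [KSS] and [AKLS]. The alternative between attracting windows and large moduli is that of [Ly] and [ALS]. The a priori bounds are those of Kozlovski and van Strien [KS], which rely on the covering lemma of Kahn and Lyubich [KL].

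### 1.1. Notation

- $\mathbb B$ is the unit ball of $\mathbb C^{d-1}$, and $D_I(z,R)$ is a hyperbolic disc in a topological disc $I$.
- $W$ is *$\delta$-inside* $I$ if an annulus of modulus $\delta$ in $I$ surrounds $W$.
- $I$ has *bounded shape* at $z$ if it contains a Euclidean disc about $z$ of radius comparable to $\operatorname{diam}I$.
- A subset of $I$ is *thick* if it fills a definite proportion of every hyperbolic disc of some fixed radius. Thickness survives the removal of boundedly many discs of bounded radius, and pullback by proper maps of bounded degree.
- $C$ denotes large constants, and $\gamma,\eta$ small positive ones.

We use the Koebe theorem in the following form.

**(K)** Let $g:A^+\to B^+$ be a proper map of discs, of degree at most $D$. Let $B$ be a disc $\delta$-inside $B^+$, with $A=g^{-1}(B)$ connected. If a connected set has relative diameter $s$ in $A$, then its image has relative diameter between $s^D/C$ and $Cs$ in $B$. If $B$ has bounded shape at $g(z)$, then $A$ has bounded shape at $z$.

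## 2. The framework

### 2.1. Puzzles

We discard the polynomials with a neutral cycle, a multiple or preperiodic critical point, or a critical point mapped to another one. They form a null set.

Let $f\in\mathcal N_d$, with Green function $g_f$. Let $\Gamma$ be the closure of a finite invariant family of periodic external rays, each of which lands together with another. The *pieces of depth $n$* are the components of $\{g_f<d^{-n}\}\setminus f^{-n}(\Gamma)$. They are Jordan domains, and any two are nested or disjoint. A piece is named by its depth and the angles of its boundary rays.

**Theorem 2.1** ([KS]; see also [CDKS]). *One can choose $\Gamma$ so that the diameters of the pieces tend to zero with the depth. Moreover, $f$ is a limit of hyperbolic polynomials.*

In particular, the Julia points whose orbits avoid a neighborhood of the critical points form a hyperbolic set, of zero area.

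The *landing domains* of a piece $I$ are the components of the set of points that enter $I$ at some time $\ge0$. Its *return domains* are the components of the set of points of $I$ that come back to $I$. We write $\mathcal L_z(I)$ for the component containing $z$ of the set of points that enter $I$ at some time $\ge1$. Each of these domains is a piece and is mapped onto $I$ with degree at most $2^{d-1}$, because its orbit passes each critical point at most once.

### 2.2. Reluctant and persistent parameters

Accumulation is a transitive relation on critical points. So there is a nonempty set $\Omega$ of critical points of one of the following kinds:

- a single point that accumulates on no critical point;
- a set in which every point accumulates on all points of $\Omega$ and on no other critical point.

Let $P$ be the closure of the forward orbits of $\Omega$. Fix $n_0$ so that the critical pieces of depth $n_0+1$ have disjoint closures and stay away from $\Gamma$, and so that those around points $c\notin\Omega$ also stay away from $P$. Call the latter pieces $U_c$, and let $Z$ be their union.

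*From now on, landing and return domains of a piece around a point of $P$ are only those whose orbits avoid $Z$ until they land.*

We call $f$ *reluctant* if, for some $c_0\in\Omega$ and some piece $Q$, there are arbitrarily deep pieces containing $f(c_0)$ that are mapped conformally onto $Q$. This is always the case for $\Omega$ of the first kind. Otherwise we call $f$ *persistent*. Then $\Omega$ is persistently recurrent in the sense of [KS], and we fix any $c_0\in\Omega$.

**Theorem 2.2** (Complex bounds; [KS], [CDKS], see also [YZ]). *If $f$ is persistent, there are constants $\delta,D$ and pieces $I_n^-\subset I_n\subset I_n^+$ shrinking to $c_0$, with the following properties.*

1. *An iterate of $f$ maps $I_{n+1}$ onto $I_n$ with degree at most $D$.*
2. *The annuli $I_n^+\setminus I_n$ and $I_n\setminus I_n^-$ have modulus at least $\delta$ and do not meet $P$.*
3. *$I_n$ has bounded shape at $c_0$, and $\mathcal L_{c_0}(I_n)$ is $\delta$-inside $I_n$.*

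We may assume that $I_0$ is deep and that $D\ge4^d$. A *successor* of a piece $I\ni c_0$ is a piece $J\ni c_0$ mapped onto $I$ by some $f^p$, $p\geq1$, with degree at most $D$, such that $c_0\notin f^j(J)$ for $0<j<p$. A point of $J$ cannot return to $J$ before time $p$.

We add to the nest the intermediate images of $I_{n+1}$ that contain $c_0$. They are pullbacks of $I_n$ of bounded degree and inherit its bounds. After renumbering and changing the constants, each *level* $I=I_n$ has the following properties.

- **(B1)** $I$ has bounded shape at $c_0$, and $P\cap I^+\subset D_I(c_0,R_0)$.
- **(B2)** A pullback of $I$ along an orbit avoiding $Z$ extends, with the same degree, to a pullback of $I^+$. So (K) applies to it when the degree is bounded.
- **(B3)** Every return domain is $\delta$-inside $I$, and so has hyperbolic diameter at most $R_1$.
- **(B4)** $I_{n+1}$ is a successor of $I_n$.

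Property (B2) holds because the critical values of the extension lie in $P$. For (B3), the extension of a return domain that does not contain $c_0$ is a piece that does not contain $c_0$ either, so it lies in $I$.

**Lemma 2.3.** *Let $Q$ be a piece.*

1. *$Q$ has a thick subset of escaping points whose orbits avoid all sufficiently deep pieces around $\Omega$, and avoid $Z$ after time $\operatorname{depth}Q$.*
2. *For each $\varepsilon>0$ there is $\eta>0$ such that every hyperbolic $\varepsilon$-disc of $Q$ contains an $\eta$-disc of escaping points whose orbits avoid all sufficiently deep pieces around $\Omega$.*

*Proof.* For (1), take the points close to $\partial Q$ whose image at depth zero has potential close to $1$, or external angle within a small multiple of $g_f$ of an angle of $\Gamma$. Their orbits stay close to the orbit of $\partial Q$ until they escape. They form a thick set, because near each corner of $Q$ both $Q$ and this set are invariant under a linearizable contraction.

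The same self-similarity sends a hyperbolic $\varepsilon$-disc near $\partial Q$ to a set of definite size, with bounded distortion and without approaching $\Omega$. Since the Julia set is nowhere dense, (2) follows. ∎

The set $\mathcal N_d$ is a countable union of sets $E$ on which all the above data are the same. These data are the angles of $\Gamma$, the critical pieces of depth $n_0+1$, the set $\Omega$, the point $c_0$, the type, the piece $Q$ or $I_0$, and all the constants. **It suffices to show that each such $E$ is null.** Unless stated otherwise, constants depend only on $E$.

### 2.3. States

A *state* of $f\in E$ consists of one piece $U_c$ around each critical point $c$. For $c\notin\Omega$ it is the piece already fixed. For $c\in\Omega$ we choose it as follows.

- If $f$ is persistent, take a level $I$ and put $U_c=\mathcal L_c(I)$.
- If $f$ is reluctant, take a deep piece $U_{c_0}$ such that $f(U_{c_0})$ is mapped conformally onto $Q$. Put $U_c=\mathcal L_c(U_{c_0})$ for $c\ne c_0$.

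Write $v_c=f(c)$, $Y_c=f(U_c)$ and $U=\bigcup U_c$. Let $Y$ be the disjoint union of the $Y_c$, and let $Y^*$ be $Y$ punctured at the points $v_c$. Let $X$ be the set of points that never enter $U$.

No forward image of a $Y_c$ is strictly contained in some $U_{c'}$. This follows from the first landing property and a comparison of depths, and, when $c\in\Omega$ and $c'\notin\Omega$, from $P\cap Z=\emptyset$. Hence $\partial Y\subset X$ and $\partial U\subset X$. In the persistent case also $\partial I\subset X$.

Each component $W$ of $\mathbb C\setminus X$ is mapped conformally onto some $U_{c'}$ at its first entry to $U$. Applying $f$ once more gives a map $G:W\to Y_{c'}$ of degree two, branched over $v_{c'}$. The components $W$ contained in $Y$ are the *branches* of the partially defined map $G:Y\to Y$. We speak of $\Omega$-branches or $Z$-branches according to their target.

A branch is *full* if it is a whole component $Y_c$. This happens only for $c\in\Omega$, and at most $d$ times in a row. The other components $Y_c$ with $c\in\Omega$ are called *principal*. They are mapped conformally onto $I$, or onto $Q$, without entering $U$.

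We let $\hat G$ be the map that follows full branches for as long as possible and then applies $G$ once more.

In the persistent case, (B1)–(B3) and (K) give the following. Each $\Omega$-branch of $\hat G$ far enough from the marked point has degree two and bounded hyperbolic diameter. It also has bounded shape at its critical point.

## 3. Uniform transversality

Let $Q(Y)$ and $Q(Y^*)$ be the spaces of integrable holomorphic quadratic differentials, with the $L^1$ norm. We use Luecking's theorem [Lu]: if $S\subset\mathbb D$ is thick, then $\int_{\mathbb D}|q|\le C\int_S|q|$ for every integrable holomorphic $q$. Applied to $zq$, it gives the same inequality when $q$ has a simple pole at $0$.

**Theorem 3.1.** *For each $R$ there is $\kappa>0$ with the following property. Let $Y$ be a state of some $f\in E$. Let $A$ be obtained from $Y$ by removing, from each $Y_c$ with $c\in\Omega$, at most $R$ hyperbolic discs of radius $R$. Let $T$ be a linear operator of norm at most $1$ on integrable quadratic differentials, equal to $\hat G_*$ on those supported in $A$. Then*
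$$\|q-Tq\|\ge\kappa\|q\|\qquad\text{for all } q\in Q(Y^*).$$

*Proof.* Suppose that $\|q\|=1$ and $\|q-Tq\|\le\varepsilon$. Let $\vartheta$ be the angle between $q$ and $\hat G^*q$, with $\cos\vartheta=0$ where $\hat G$ is undefined. Pairing $Tq$ with $\bar q/|q|$ gives
$$\int_A|q|\,(1-\cos\vartheta)\le\varepsilon. \tag{3.1}$$
Pairing it with the restriction of $\bar q/|q|$ to $Y\setminus B$ gives, for every measurable $B$,
$$\int_{A\cap\hat G^{-1}B}|q|\le\int_B|q|+\varepsilon. \tag{3.2}$$

By these inequalities, the points that leave the domain of $\hat G$ after a bounded number of steps, staying in $A$ until then, carry mass at most $C\varepsilon$. By Lemma 2.3(1), they form a thick subset of each $Y_c$ with $c\notin\Omega$. These components therefore carry mass at most $C\varepsilon$. In the reluctant case the same applies to all components, and the theorem follows.

In the persistent case we argue by contradiction, along a sequence with $\varepsilon\to0$. Identify each $(Y_c,v_c)$ with $(\mathbb D,0)$. After passing to a subsequence, every compact set far enough from $0$ eventually lies in $A$.

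*Step 1: a nonzero limit.* Let $B$ be the union of the discs $D_{Y_c}(v_c,1)$, $c\in\Omega$. Far from the marked point, $\hat G^{-1}B$ fills a definite part of each $\Omega$-branch, and these branches have bounded diameter. So $\hat G^{-1}B$, together with the points outside all $\Omega$-branches, is thick. The latter points carry mass $O(\varepsilon)$ in $A$.

By Luecking's theorem and (3.2), $\int_B|q|$ is bounded below. A subsequence thus converges to differentials $q_c$ with at most a simple pole at $0$, and the set $\Sigma=\{c\in\Omega:q_c\not\equiv0\}$ is not empty.

*Step 2: the limit has no pole.* Each $Y_c$, $c\in\Omega$, is mapped conformally onto a piece containing a critical point, either $I$ or some $U_{c'}$. So it carries a holomorphic involution $\iota$ with $\hat G\circ\iota=\hat G$. By (B1), the fixed point of $\iota$ is at bounded distance from $0$, so we may assume that $\iota$ converges.

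By (3.1), $q_c$ and $\iota^*q_c$ have the same argument on an open set. Hence $\iota^*q_c=aq_c$ with $a>0$, and $a=1$ because $\iota^2=\mathrm{id}$. A pole of $q_c$ would then be at the fixed point of $\iota$. But a differential invariant under $z\mapsto-z$ has no simple pole at $0$. So $q_c$ is holomorphic.

*Step 3: counting zeros.* Fix $c\in\Sigma$ and a small disc $\Delta$, far from $0$, on whose closure $q_c\ne0$. By (3.1) and (3.2), the branches with target in $\Sigma$ cover a proportion of $\Delta$ tending to one. So we can choose a branch $W$ meeting $\Delta$, with a fixed target $c'\in\Sigma$, on which the $|q|$-average of $1-\cos\vartheta$ tends to zero. Parametrize it by a conformal map $\psi:\mathbb D\to W$ with $\hat G\circ\psi(z)=z^2$.

Suppose that $\psi'(0)\to0$. Then $\psi^*q/|\psi'(0)|^2$ has a limit without zeros. This limit has the same argument as $(z^2)^*q_{c'}$, so it is a constant multiple of it. That is impossible, because $(z^2)^*q_{c'}$ vanishes at $0$.

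So $\psi$ converges to a univalent map with relatively compact image, and $\psi^*q_c=a\,(z^2)^*q_{c'}$ with $a>0$. Let $\nu(c)$ be the number of zeros of $q_c$. Then $\nu(c')$ is finite and $\nu(c)\ge2\nu(c')+2$. Repeating the argument from $c'$ gives an infinite decreasing sequence of nonnegative integers, a contradiction. ∎

**Corollary 3.2.** *There is $\kappa>0$ such that $\|q-sG_*q\|\ge\kappa\|q\|$ for all $q\in Q(Y)$ and $s\in[0,1]$.*

*Proof.* Let $\Pi$ be the push-forward by the full branches, a nilpotent contraction. Then $\hat G_*=(G_*-\Pi)(1-\Pi)^{-1}$. The differential $\hat q=(1-\Pi)q$ lies in $Q(Y^*)$ and satisfies $\hat q-\hat G_*\hat q=q-G_*q$. Theorem 3.1 gives the case $s=1$, hence also the case of $s$ close to $1$. For the other values use $\|q-sG_*q\|\ge(1-s)\|q\|$. ∎

## 4. Charts in parameter space

We use two standard facts; see [GL].

First, the Bers embedding is a bounded holomorphic map on the unit ball of Beltrami coefficients. It has a linear section on a ball of universal radius. Its derivative at $0$ is, up to universal constants, the quotient map onto the dual of the space of integrable holomorphic quadratic differentials.

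Second, suppose that a quasiconformal map is replaced, on each member of a family of disjoint Jordan domains, by a $K$-quasiconformal map with the same boundary values. Then the result is quasiconformal, and its coefficient is unchanged elsewhere. We call this *gluing*.

### 4.1. The distance between puzzles

A polynomial $f'$ *shadows* $(f,Y)$ with dilatation $K$ if there are $K$-quasiconformal maps $h:\mathbb C\to\mathbb C$ and $\hat h_c:Y_c\to h(Y_c)$ such that:

- $h(z)=z+O(1)$ at infinity;
- $h$ is conformal almost everywhere on $X$, and $h\circ f=f'\circ h$ on $X$;
- $\hat h_c=h$ on $\partial Y_c$, and $\hat h_c(v_c)$ is the critical value of $f'$ on $h(U_c)$.

Let $d_Y(f,f')$ be the infimum of $\log K$.

If a point of an external ray lies in $X$, so does the part of the ray beyond it. Hence $h$ is given by Böttcher coordinates on the boundaries of pieces contained in $X$, and depends there only on $f'$. These pieces, and the state itself, are thus transported canonically to $f'$, and we keep the same names for them.

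Composition shows that $d_Y$ is a distance. If $Y'_c\subset Y_c$ for all $c$, then
$$d_Y\le d_{Y'}. \tag{4.1}$$

**Theorem 4.1.** *There is $C_0$ such that each state $Y$ of each $f\in E$ has a holomorphic chart $\Psi:\mathbb B\to\mathcal P_d$, $t\mapsto f_t$, with $f_0=f$ and the following properties.*

1. *$|t-t'|/C_0\le d_Y(f_t,f_{t'})\le C_0|t-t'|$.*
2. *The image contains the $d_Y$-ball of radius $1/C_0$ about $f$.*
3. *The shadowing maps $h_t$ form a holomorphic motion of $\mathbb C$. They satisfy $h_t\circ f=f_t\circ h_t$ off $U$, and $h_{t'}\circ h_t^{-1}$ has dilatation $1+O(|t-t'|)$.*

*Proof.* For a Beltrami coefficient $\mu$ on $Y$, let $G^*\mu$ be its pullback on the branches and $0$ elsewhere. By gluing, the class of $G^*\mu$ in the Teichmüller space $T(Y)$ depends only on the class of $\mu$ in $T(Y^*)$. Consider the equation
$$[\mu]=[G^*\mu]\quad\text{in }T(Y). \tag{4.2}$$

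In Bers coordinates on $T(Y^*)$, this is the zero set of a bounded holomorphic map. Its derivative at $0$ is the adjoint of $1-G_*:Q(Y)\to Q(Y^*)$. By Corollary 3.2, the derivative is onto, with a uniform bound. By the same corollary, its index equals that of the adjoint of the inclusion $Q(Y)\subset Q(Y^*)$, which is $d-1$.

By the implicit function theorem, the solutions near $0$ form a graph over a ball of definite radius in a space of dimension $d-1$. This gives coefficients $\mu_t$, holomorphic in $t\in\mathbb B$, whose classes are at Teichmüller distance comparable to $|t-t'|$.

Put $f^*\mu_t$ on $U$, pull it back to the other components of $\mathbb C\setminus X$, and put $0$ on $X$. Let $h_t(z)=z+O(1)$ integrate this coefficient. By (4.2) there are maps $\hat h_c$ on $Y_c$, with coefficient $\mu_t$ and the boundary values of $h_t$. Define
$$f_t=h_t\circ f\circ h_t^{-1}\ \text{ off }h_t(U),\qquad f_t=\hat h_c\circ f\circ h_t^{-1}\ \text{ on }h_t(U_c).$$
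This map is quasiregular and conformal almost everywhere, so it is a monic polynomial. We center it by translating $h_t$. It depends holomorphically on $t$, as one sees near infinity. This gives (3) and the upper bound in (1).

Conversely, suppose that $f'$ shadows $f$. Lift $\hat h_c$ to $U_c$, lift further to all components of $\mathbb C\setminus X$, and glue the result into $h$. This shows that the coefficient $\mu$ of $\hat h$ solves (4.2) and that $f'$ is the associated polynomial, which proves (2).

Finally, the class $[\mu]\in T(Y^*)$ is determined by the boundary values and the marked points, hence by $f'$. This gives the lower bound in (1). ∎

The images of all the charts lie in a bounded subset of $\mathcal P_d$. We write $v_c(t)$ for the critical values of $f_t$. The point $h_t^{-1}(v_c(t))$ lies within hyperbolic distance $C|t|$ of $v_c$. As a function of $t$ it is uniformly quasiregular on complex lines, as is always the case for a holomorphic function read through a holomorphic motion [Ly]. In particular, these functions are equicontinuous.

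### 4.2. Realizing perturbations

Let $\mathcal F$ be a finite set of $\Omega$-branches, lying in components $Y_c$ with $c\in\Omega$ and containing all full branches. Let $\tau$ and $\sigma_W$, for $W\in\mathcal F$, be $(1+\varepsilon)$-quasiconformal homeomorphisms of $Y$ and $W$. Put $\tilde G=\tau\circ G\circ\sigma_W$ on each $W\in\mathcal F$. We make two assumptions.

- The non-full branches in $\mathcal F$, and the sets where $\tau$ or a $\sigma_W$ is not the identity, are covered by $R$ hyperbolic discs of radius $R$ in the components $Y_c$, $c\in\Omega$.
- A $\tilde G$-orbit that meets a point where one of these maps is not conformal leaves $\mathcal F$ within $2d$ steps.

**Proposition 4.2.** *If $\varepsilon\le\varepsilon(R)$, there are $t$ with $|t|\le C(R)\varepsilon$ and a uniformly quasiconformal map $g:Y\to h_t(Y)$ such that:*

1. *$g=h_t$ off the branches;*
2. *$g(\tau(v_c))=v_c(t)$;*
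3. *$g$ conjugates $\tilde G$ on $\mathcal F$ to the map $G$ of $f_t$.*

*Proof.* Given $\mu$, define $\nu$ by $\nu=G^*\mu$ off $\mathcal F$, by $\nu=\tilde G^*\nu$ on $\mathcal F$, and by $\nu=0$ at points that never leave $\mathcal F$. Put $\mathcal T\mu=\tau^*\nu$.

Each orbit picks up dilatation $1+O(\varepsilon)$. So $\mathcal T$ is holomorphic and $O(\varepsilon)$-close to the linear operator obtained by keeping only the rotation part of the pullback formula. That operator is the adjoint of an operator $T$ as in Theorem 3.1. Here $A$ is the complement of the $R$ discs and of their preimages under full branches.

Consider the equation $[\mu]=[\mathcal T\mu]$ in $T(Y^*)$. In Bers coordinates, the difference of its two sides is $O(\varepsilon)$ at $\mu=0$, and its derivative there is onto with a uniform bound. By Graves' open mapping theorem, it has a solution with $\|\mu\|_\infty\le C\varepsilon$.

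On each branch, $\nu$ is then Teichmüller equivalent to $G^*\mu$. Therefore $[G^*\mu]=[\nu]=[\mu]$ in $T(Y)$, and $[\mu]=[\mu_t]$ for some $t=O(\varepsilon)$. Gluing gives a map $g$ with coefficient $\nu$ that satisfies (1).

The map $g\circ\tau$ has coefficient $\mathcal T\mu$, which gives (2). For $W\in\mathcal F$, the map $g\circ\tilde G\circ g^{-1}$ is holomorphic on $h_t(W)$ and has the same boundary values as the map $G$ of $f_t$. This gives (3). ∎

### 4.3. Nearly equal levels

In the persistent case, let $w_c$ be the first landing point of $c\in\Omega$ in $I$. Put $R_2=R_0+R_1+10$.

**Lemma 4.3.** *There is $\eta>0$ with the following property. Let $\Psi$ be the chart of a level $I$, and let $f'\in E\cap\Psi(\eta\mathbb B)$. Let $I'$ be a level of $f'$ with $D_I(c_0,R_2)\subset I'\subset I$, and let $Y'$ be its state. Then $d_{Y'}(f',\cdot)\le C\,d_Y(f',\cdot)$ on $\Psi(\eta\mathbb B)$.*

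*Proof.* Take $f'$ as the base point of the motion $h_t$. On a definite ball about it, the points $w_c(t)$ stay in $h_t(D_I(c_0,R_0+3))$. Note that $w_c$ is also the first landing point of $c$ in $I'$.

Let $X'$ be the set of points that never enter $U'$. Take $z\in X'$ whose orbit eventually stays in $X$. After each entry to $U$, the orbit lands at a point $y\in I\setminus I'$. Either $y\in X$, or $y$ lies in a component of $\mathbb C\setminus X$ that is disjoint from $D_I(c_0,R_0+3)$.

By induction on the number of entries, $y$ continues holomorphically, along $h_t$ in the first case and inside the moving component in the second. It therefore avoids all the points $w_c(t)$. So $z$ continues holomorphically without meeting a critical point, and distinct such points never collide.

These points are dense in $X'$, since they include the boundary points of the deep pieces around any point of $X'\cap J_{f'}$. Thus $X'$ moves holomorphically over a definite ball, and $v_c(t)$ avoids $\partial Y'_c$. The motion is conformal on the escaping part of $X'$, and the rest of $X'$ has zero area. Słodkowski's theorem on complex lines now gives shadowing maps for $Y'$, with dilatation $1+O(d_Y)$. ∎

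## 5. The geometry of the nest

Let $f\in E$ be persistent. Define
$$m_n=1+\log\frac{\operatorname{diam}I_n}{\max_W\operatorname{diam}W},\qquad s_n=m_1+\dots+m_n,$$
where $W$ runs over the return domains of $I_n$.

A *$\delta'$-chain* is a sequence of pieces $J_1\supset\dots\supset J_l\ni c_0$ such that $J_{i+1}$, and every return domain of $J_i$, is $\delta'$-inside $J_i$. Constants in the next lemma depend on $\delta'$.

**Lemma 5.1.**

1. *In a $\delta'$-chain, every landing domain of $J_l$ that lies in $J_1$ is $\gamma(l-1)$-inside $J_1$.*
2. *For $n<n'$, some landing domain of $I_{n'}$ in $I_n$ has diameter at least $e^{-C(s_{n'}-s_n)}\operatorname{diam}I_n$.*
3. *A $\delta'$-chain between $I_n$ and $I_{n'}$ has length at most $C(s_{n'}-s_n)+C$.*

*Proof.* (1) Let $L_i$ be the landing domain of $J_i$ containing the given one. The map $L_i\to J_i$ has bounded degree. It sends $L_{i+1}$ onto $J_{i+1}$ or into a return domain of $J_i$. So $L_{i+1}$ is $\gamma$-inside $L_i$, and the moduli add.

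(2) By (B4), the map $I_j\to I_{j-1}$ sends the largest return domain of $I_j$ into a landing domain of $I_j$. By (K), that landing domain has relative diameter at least $e^{-Cm_j}$ in $I_{j-1}$. Pull it back to the largest landing domain of $I_{j-1}$ in $I_n$, apply (K) again, and argue by induction on $j$.

(3) Combine (1) and (2). ∎

Given $M$, call the index $n$ *tame* if
$$m_{n'}\le\max\big(M,\sqrt{n'-n}\big)\quad\text{for all }n'\ge n.$$

**Proposition 5.2.** *Let $n$ be tame and $I=I_n$, with its state $U$. The components of $\mathbb C\setminus X$ that lie in $I$ and meet $P$ are bounded in number, and have diameter comparable to $\operatorname{diam}I$. The constants depend on $M$.*

*Proof. Step 1: $I$ has boundedly many successors, and they all contain $I_{n+L}$ for a bounded $L$.*

Let $J$ be a successor with $I_{n'+1}\subsetneq J\subset I_{n'}$. The map $J\to I$ sends return domains of $J$ into landing domains of $I_{n'}$. By Lemma 5.1(1), these return domains are $\gamma(n'-n)$-inside $J$.

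Now $I_{n'+2}\subset\mathcal L_{c_0}(J)$. So every landing domain of $I_{n'+2}$ in $I_{n'}$ is $\gamma'(n'-n)$-inside a landing domain of $J$, for some $\gamma'>0$. By Lemma 5.1(2),
$$n'-n\le C(m_{n'+1}+m_{n'+2}).$$
Tameness then bounds $n'-n$.

The map $J\to I$ also sends every smaller successor, and every return domain of $J$, into a return domain of $I$. So the successors form a $\delta'$-chain, and Lemma 5.1(3) bounds their number.

*Step 2: finiteness.* Let $W$ be a return domain of $I$ that meets $P$ and does not contain $c_0$. Then $\mathcal L_{c_0}(W)$ is a successor of $I$, and it determines $W$. So boundedly many return domains meet $P$.

Suppose that a point of $P\cap I$ returns $l$ times to $I$ before entering $U$. It then lies in $l$ strictly nested pieces mapped conformally onto $I$, and these give $l$ distinct successors in the same way. So $l$ is bounded. By (K), it remains only to bound from below the size of a return domain $W$ meeting $P$.

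*Step 3: size.* Normalize $\operatorname{diam}I=1$. Let $x\in W\cap P$ and suppose that $s=\operatorname{diam}W$ is small.

Let $W'$ be another return domain meeting $P$. By (B1) and (K), the distances from $x$ to the points of $W'\cap P$ are comparable to each other, and are at least $\gamma\operatorname{diam}W'$. Since there are boundedly many $W'$, we can find concentric round discs $W\subset\Delta'\subset\Delta\subset I$ with these properties:

- the ratio of their radii is at least $s^{-\gamma}$;
- every return domain that contains a point of $P\cap\Delta$ lies in $\Delta'$.

Let $\mathcal C$ be the union of those return domains. Pull $\Delta$ back along an orbit that starts in $I$, avoids $Z$, and stops at its first entry to $\mathcal C$.

This pullback meets each critical point at most once. Indeed, if it met one twice, then at some intermediate time it would contain a point of $\mathcal C$. The corresponding pullback of $I$ would then lie in a component of $\mathcal C$, and the orbit would have entered $\mathcal C$ earlier.

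So all first entry domains of $\mathcal C$ in $I$ are $\gamma\log(1/s)$-inside $I$. By Step 1, the orbit of $I_{n+L}$ enters $W$, so the same holds for all landing domains of $I_{n+L}$ in $I$. Lemma 5.1(2) and tameness now bound $s$ from below. ∎

## 6. Local volume estimates

Fix a small $r_0$. For a chart $\Psi$ and $r\le r_0$, define the *boxes*
$$B=\Psi(r\mathbb B),\qquad \hat B=\Psi(20r\mathbb B).$$

**Lemma 6.1.**

1. *If $S\subset r\mathbb B$, then $\operatorname{vol}\Psi(S)\le C\,\dfrac{|S|}{|r\mathbb B|}\operatorname{vol}\hat B$.*
2. *Let $\mathcal W$ be the image of a ball of radius $\eta r$ centered in $r\mathbb B$. Then $\operatorname{vol}B\le C(\operatorname{vol}\mathcal W)^\alpha(\operatorname{vol}\hat B)^{1-\alpha}$, where $C$ and $\alpha\in(0,1)$ depend only on $\eta$ and $d$.*
3. *Let $\varphi:5\mathbb B\to\mathbb D$ be continuous and $K$-quasiregular on complex lines. Suppose that $|\varphi(t_1)-\varphi(0)|\ge\eta$ for some $t_1\in\mathbb B$. Then $|\varphi^{-1}(S)\cap\mathbb B|\le C|S|^\gamma$ for all measurable $S$, with constants depending on $K$, $\eta$ and $d$.*

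*Proof.* Items (1) and (2) are the submean inequality and Hadamard's three balls inequality, applied to the holomorphic Jacobian of $\Psi$.

For (3), each $t\in\mathbb B$ has $\varphi(t)$ at distance at least $\eta/2$ from $\varphi(0)$ or from $\varphi(t_1)$. Consider the line through $t$ and the corresponding point $0$ or $t_1$. On it, $\varphi$ is a quasiconformal map followed by a bounded holomorphic function of definite oscillation. The Remez inequality and quasiconformal area distortion give the estimate on that line. Integrate over the two pencils of lines. ∎

### 6.1. The reluctant case

**Proposition 6.2.** *If the polynomials of $E$ are reluctant, then $E$ is null.*

*Proof.* Given $i$, choose for each $f\in E$ the shallowest state in which $Y_{c_0}$ has depth at least $i$. Take $r=r_0$.

Suppose that two boxes $\hat B$ meet. Their states, seen at a common parameter, are nested. They are in fact equal: otherwise the shallower one would be transported to the center of the other box, against the choice of state there. By Theorem 4.1, a maximal separated family of centers gives boxes $B$ that cover $E$ and boxes $\hat B$ of bounded overlap.

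Fix a small $\varepsilon$. After subdividing $E$, we may assume that Lemma 2.3(2) holds for $Q$ with uniform constants. For large $i$, there is then an $\eta$-disc in $Y_{c_0}$, within distance $\varepsilon$ of $v_{c_0}$, each point of which either is an escaping point of $X$ or lies in a $Z$-branch.

Apply Proposition 4.2, with $\mathcal F$ the set of full branches and with $\tau$ moving $v_{c_0}$ to the center of this disc. By equicontinuity of $h_t^{-1}(v_{c_0}(t))$, we obtain a ball of definite radius, centered in $r\mathbb B$, on which the orbit of $c_0$ escapes or enters $Z$. Let $\mathcal W$ be its image.

For a parameter in $\mathcal W$, the orbit of $c_0$ neither leaves $\{g_f<1\}$ nor enters $Z$ before time $i-C$. So a given polynomial lies in such a set $\mathcal W$ for only finitely many $i$. Hence the volume $\omega_i$ of the union of the sets $\mathcal W$ tends to zero. By Lemma 6.1(2), Hölder's inequality and bounded overlap, the outer measure of $E$ is at most $C\omega_i^\alpha$. ∎

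*From now on the polynomials of $E$ are persistent.*

### 6.2. Levels with small return domains

**Proposition 6.3.** *Let $m$ be large, let $I=I_n$ with $m_n\ge m$, and put $r=e^{-m/2}$. Consider the polynomials of $E\cap B$ whose set $P$ avoids the annulus $D_I(c_0,R_2)\setminus D_I(c_0,R_0+1)$. They lie in a measurable set of volume at most $Ce^{-\gamma m}\operatorname{vol}\hat B$.*

*Proof.* In this proof, a *domain* is a component $W\subset I$ of $\mathbb C\setminus X$ that first enters $U$ in some $U_c$ with $c\in\Omega$. Let $H:W\to I$ be this entry followed by the first landing of $U_c$ in $I$. It has bounded degree, and its critical values are among the points $w_c$. Domains at bounded distance from $c_0$ have hyperbolic diameter $O(e^{-m})=O(r^2)$.

For $|t|<20r$, the points $h_t^{-1}(w_c(t))$ stay in the discs $D_I(w_c,Cr)$. Let $S$ be the union of these discs and of the domains that meet them.

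Fix a hyperbolic unit disc $\Delta$ in the middle of the annulus. Let $D_0$ consist of the points of $I$ that lie in no domain, together with the domains contained in $\Delta$. Let $\mathcal D$ be the set of points whose $H$-orbit reaches $D_0$ without meeting $S$ at any positive time up to that moment.

*The complement of $\mathcal D$ is small.* By (K), in every domain a proportion at least $\gamma$ is mapped by $H$ into $D_0\setminus S$, and a proportion at most $Cr^\gamma$ is mapped into $S$.

A domain not contained in $S$ has a collar of definite modulus that is free of critical values. So its pullbacks, along orbits that avoid $S$ at positive times, are conformal with bounded distortion. The same proportions therefore hold in these pullbacks. Summing a geometric series, the complement of $\mathcal D$ fills a proportion at most $Cr^\gamma$ of each domain.

*The set $\mathcal D$ moves holomorphically over $20r\mathbb B$.* Use $h_t$ on $D_0$ and lift inductively by the maps $H$ of $f_t$. A point outside $S$ either follows $h_t$ or stays in its own domain. It therefore never meets a critical value, and the lifts exist and remain distinct.

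By the Bers–Royden theorem [BR], [Mi], the motion extends to a motion $k_t$ of the plane over $5r\mathbb B$, with bounded dilatation.

*The critical value moves.* Let $Y_c$ be a principal component, identified with $I$, and put $\varphi(t)=k_t^{-1}(w_c(t))$. Since $k_t=h_t$ off the domains, $\varphi$ takes its values within distance $Cr$ of $w_c$.

The circle of radius $\eta r$ about $w_c$ contains a point $y\in X$. Indeed, it is too large to lie in a domain. It cannot lie in a $Z$-branch either, since that branch is simply connected and does not contain $w_c$.

Apply Proposition 4.2 with $\mathcal F$ the set of full branches and $\tau(w_c)=y$. If $\eta$ is small, this gives $t_1\in r\mathbb B$ with $\varphi(t_1)=y$.

For the polynomials in the statement, the $H$-orbit of $w_c(t)$ is defined forever and avoids $h_t(\Delta)$. So $\varphi(t)\notin\mathcal D$. Rescale by $r$, and apply Lemma 6.1(3) and then Lemma 6.1(1). ∎

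### 6.3. Tame levels

**Proposition 6.4.** *Let $n$ be tame and $r=r_0$. There is a ball of definite radius, centered in $r\mathbb B$, whose image $\mathcal W$ has the following property. Every polynomial in $\mathcal W$ has an attracting cycle that meets $\bigcup_{c\in\Omega}U_c$. Each point of this cycle in $U_c$ is the center of a disc in the basin whose radius is comparable to $\operatorname{diam}U_c$. The constants depend on $M$.*

*Proof.* Let $\mathcal F$ consist of the full branches and of those branches in principal components whose images in $I$ meet $P$. Let $F$ be the restriction of $G$ to $\mathcal F$. The $G$-orbits of the points $v_c$, $c\in\Omega$, stay in $\mathcal F$.

Identify each $(Y_c,v_c)$ with $(\mathbb D,0)$. Then $F$ is described by univalent maps $\psi_W:\mathbb D\to\mathbb D$ with $F\circ\psi_W(z)=z^2$. By Proposition 5.2 and (B1)–(B3), these data form a precompact family as $f$ and the tame index $n$ vary. The data $F_t$ of $f_t$ depend equicontinuously on $t$.

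*For some arbitrarily small $t$, the map $F_t$ has an attracting cycle.* Otherwise all cycles of $F_t$ remain repelling for small $t$. By the $\lambda$-lemma, the closure $\mathcal K$ of the set of periodic points moves holomorphically, and the motion conjugates the dynamics.

Pieces shrink, and every point of $\Omega$ accumulates on all the others. So $\mathcal K$ is the whole non-escaping set of $F$. It contains the critical point of $F$ corresponding to $c_0$, and $F|_{\mathcal K}$ is not locally injective there. The motion must carry this point to the critical point of $F_t$. Hence $c_0$ lies in the Julia set of $f_t$ for all small $t$. The image of the chart is open, so this contradicts Theorem 2.1.

*Uniformity.* Choose a fine finite net in the family of data. For each of its elements, fix a close perturbation $F^*$ with an attracting cycle. Fix also discs about the points of this cycle, each mapped compactly into the next.

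Any datum $F$ is close to one of the maps $F^*$. Set $\sigma_W=\psi_W\circ(\psi_W^*)^{-1}$ on $\psi_W(\{|z|\le\rho\})$, and interpolate to the identity in a slightly larger disc. We fix $\rho$ beforehand, so close to $1$ that two things hold: the cycle lies in the region where $\sigma_W$ is conformal, and points of the interpolation annuli leave $\mathcal F$ within $d+1$ steps.

Then $G\circ\sigma_W=F^*$ near the cycle. By Proposition 4.2 with $\tau=\mathrm{id}$, there is $t_1\in r\mathbb B$ such that $F_{t_1}$ is conjugate to $F^*$ on these discs, by a uniformly quasiconformal map. The images of the discs are again mapped into one another with a definite margin. By equicontinuity, this persists on a ball of definite radius about $t_1$. ∎

## 7. The volume of the strong bifurcation locus

### 7.1. A covering lemma

Fix $r\le r_0$ and $N\geq 1$. Consider any family of pairs $(f,n)$ with $f\in E$ and $s_n(f)\le N$.

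A pair with level $I$ and box $B$ *absorbs* $(f,n)$ if $f\in B$ and, in the dynamical plane of $f$,
$$D_I(c_0,R_2)\subset I_n(f)\subset I.$$
By (B3), it absorbs at most one pair $(f,n)$ for each $f$. By (B1), the set $P$ of such an $f$ avoids the annulus in Proposition 6.3.

Go through the pairs in order of increasing depth, and select each pair that is not absorbed by one selected before it. Every pair is then absorbed by a selected pair.

**Lemma 7.1.** *Let $f'$ be a polynomial. If it lies in the boxes $\hat B$ of $l$ selected pairs, then their levels contain a $\delta'$-chain for $f'$ of length at least $l/C$. Moreover $l\le CN$. The constants are independent of $r$ and $N$.*

*Proof.* List these pairs as $(f_i,n_i)$ in the order of selection, with states $Y_i$ and boxes $B_i$. Their levels $J_i$ form a decreasing sequence of pieces of $f'$. They have bounded shape and return domains well inside, because $f'$ shadows $f_i$ with small dilatation.

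Group the $J_i$ into blocks according to their conformal radius at $c_0$, so that within a block the radii differ by a factor close to $1$. Taking one level from every $C$-th block gives a $\delta'$-chain for $f'$. By (4.1), this is also a chain for $f_l$, with a smaller $\delta'$, lying between $I_0(f_l)$ and $I_{n_l}(f_l)$. By Lemma 5.1(3), there are at most $CN$ blocks.

It remains to bound the size of a block. Renumber so that the block starts with $J_1$. For $i<j$ in the block, $J_j$ contains $D_{J_i}(c_0,R_2+1)$ in the plane of $f'$. So it contains $D_{J_i}(c_0,R_2)$ in the plane of $f_j$.

The $j$-th pair was not absorbed by the $i$-th, so $f_j\notin B_i$ and $d_{Y_i}(f_i,f_j)\ge r/C_0$. Lemma 4.3 then gives
$$d_{Y_1}(f_i,f_j)\ge r/C.$$
On the other hand, (4.1) gives $d_{Y_1}(f_1,f_j)\le Cr$. So the $f_j$ are $r/C$-separated points in a ball of radius $Cr$ of a single chart, and their number is bounded. ∎

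All boxes lie in a bounded set, so
$$\sum_{\text{selected}}\operatorname{vol}\hat B\le CN. \tag{7.1}$$

### 7.2. Proof of Theorem 1.1

By Proposition 6.2, we may assume that $E$ consists of persistent polynomials. Suppose that $E$ has positive outer measure.

*Step 1: large values of $m_n$ are rare.* For large $j$, apply the selection to the pairs with $s_n\le N$ and $2^j\le m_n<2^{j+1}$, taking $r=e^{-2^{j-1}}$. By Proposition 6.3 and (7.1), the number of such indices $n$ is bounded on $E$ by a measurable function whose integral is at most
$$CN\exp(-\gamma2^j). \tag{7.2}$$

Apply the Borel–Cantelli lemma along dyadic values of $N$. We obtain a set $E'\subset E$ of outer measure $a>0$ and a number $N_0$ such that, on $E'$ and for every $N\ge N_0$,
$$s_n\le N\ \Longrightarrow\ m_n\le2N^{1/4}. \tag{7.3}$$

*Step 2: many levels are tame.* By (7.2), the sum of $m_n^2$ over the indices with $s_n\le2N$ and $m_n>M$ is bounded by a function of integral at most $CNe^{-\gamma M}$. Fix $M$ so large that, for every $N$, this sum is at most $N/(16M)$ outside a set of measure $a/2$.

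Let $f\in E'$ lie outside that set, and let $N$ be large. By (7.3), the last partial sum $s_n\le N$ is at least $N/2$. So at least $N/(4M)$ indices satisfy $s_n\le N$.

Such an index $n$ fails to be tame only if $m_{n'}>M$ and $0\le n'-n<m_{n'}^2$ for some $n'$. This cannot happen with $s_{n'}>2N$, because (7.3) would then give
$$n'-n\ge\tfrac14s_{n'}^{3/4}>m_{n'}^2.$$
The indices $n'$ with $s_{n'}\le 2N$ account for at most $N/(8M)$ values of $n$. So $f$ has at least $N/(8M)$ tame indices with $s_n\le N$.

*Step 3: too many attracting cycles.* Apply the selection to the tame pairs with $s_n\le N$, taking $r=r_0$. By Step 2,
$$\sum_{\text{selected}}\operatorname{vol}B\ge\frac{aN}{16M}. \tag{7.4}$$

We claim that the sets $\mathcal W$ of Proposition 6.4 have overlap bounded independently of $N$. A polynomial has at most $d-1$ attracting cycles. So it suffices to bound the number $l$ of selected pairs for which it has one given cycle.

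By Lemma 7.1, the levels of these pairs contain a $\delta'$-chain of length at least $l/C$. Let $U$ and $U'$ be the states of its first and last members. The cycle has a point in some $U'_c$ with $c\in\Omega$.

By Lemma 5.1(1), pulled back by the first landing map of $U_c$, the piece $U'_c$ is $(\gamma l-C)$-inside $U_c$. The boundary of $U'_c$ contains no attracted point. So $U'_c$ contains the disc given by Proposition 6.4, whose size is comparable to that of $U_c$. This bounds $l$ and proves the claim.

Hence $\sum\operatorname{vol}\mathcal W\le C(M)$. By Lemma 6.1(2), Hölder's inequality and (7.1),
$$\sum_{\text{selected}}\operatorname{vol}B\le C\Big(\sum\operatorname{vol}\mathcal W\Big)^\alpha\Big(\sum\operatorname{vol}\hat B\Big)^{1-\alpha}\le C(M)\,N^{1-\alpha},$$
with $\alpha=\alpha(M)>0$. For large $N$ this contradicts (7.4). So $E$ is null, and Theorem 1.1 follows. ∎
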